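# A conformal positive mass theorem and the Yamabe problem for curl in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Yamabe problem for the curl operator in every conformal class on every closed oriented 3-manifold that has no map of nonzero degree to the 3-torus. We prove the same for the conformally invariant Sobolev–curl inequality. On every smooth topological ball in ℝ³ with the metallic boundary condition, we show that this inequality has an optimizer, and that round balls uniquely maximize its constant. The main tool is a positive mass theorem with no curvature hypothesis. Its topological hypothesis cannot be removed.

## 1. Introduction

Mederski and Szulkin [1] began an Aubin–Talenti and Brezis–Nirenberg theory for curl, based on the case $p=2$ of
$$\|\operatorname{curl}u\|_p\ge C\inf_{\operatorname{curl}w=0}\|u+w\|_{3p/(3-p)} .$$
The central questions are how the best constant depends on the geometry and when it is attained. We study them at $p=3/2$, where the inequality is conformally invariant.

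Let $(M,g)$ be a smooth, closed, connected, oriented 3-manifold, and let $\operatorname{curl}=\star d$. For 1-forms $\alpha\in L^3$ with $d\alpha\in L^{3/2}$, define
$$Y(M,g)=\inf_{\int\alpha\wedge d\alpha>0}\frac{\|d\alpha\|_{3/2}^2}{\int\alpha\wedge d\alpha},\qquad 
S(M,g)=\inf_{d\alpha\ne0}\frac{\|d\alpha\|_{3/2}}{\inf_{dw=0}\|\alpha+w\|_3}.$$
For a bounded domain $\Omega\subset\mathbb R^3$, let $W_0(\Omega)$ be the closure of $C_c^\infty$ in the norm $\|\alpha\|_3+\|d\alpha\|_{3/2}$. This encodes the metallic condition $\nu\times\alpha=0$. Define $\bar S(\Omega)$ like $S$, with $\alpha,w\in W_0(\Omega)$. The associated equations are
$$\operatorname{curl}\alpha=|\alpha|\alpha, \tag{1}$$
$$\operatorname{curl}\big(|\operatorname{curl}\alpha|^{-1/2}\operatorname{curl}\alpha\big)=|\alpha|\alpha. \tag{2}$$
A *ground state* is a nonzero weak solution with least $\|\alpha\|_3$. We write $\mathbb S^3$ for the round sphere, $\mathbb B_r$ for a Euclidean ball of radius $r$, and $\mathbb B=\mathbb B_1$.

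### Previous results

- Frank and Loss [3] proved that $S(\mathbb S^3)$ is attained. Attainment on $\mathbb R^3$ for all $1<p<3$ is in [2]. The value of $S(\mathbb S^3)$ and its optimizers remain unknown [4].
- Enciso, Gerner and Peralta-Salas [5] related $Y$ to optimal metrics for the first curl eigenvalue.
- Wang and Zhang [6] proved that $Y(\mathbb S^3)=2(2\pi^2)^{1/3}$. They observed that $Y(M,g)\le Y(\mathbb S^3)$ and that strict inequality implies attainment. They asked whether the inequality is strict for every non-round conformal class. This *curl-Yamabe problem*, posed in dimensions $n\equiv3\pmod 4$, is also the subject of [7], which I could consult only in part. I know of no earlier answer covering all conformal classes on any 3-manifold, even the sphere.
- Problem (P5) of [1] asks, for $p=2$, how the domain and whole-space constants compare. Liu, Wang, Wang and Yang [8] showed, for all $1<p<3$, that the domain constant tends to zero on thin boxes.

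### New results

Consider the condition
$$\int_M\theta_1\wedge\theta_2\wedge\theta_3=0\quad\text{for all smooth closed 1-forms }\theta_1,\theta_2,\theta_3. \tag{$*$}$$
Equivalently, $M$ has no map of nonzero degree to $T^3$. It holds whenever $b_1(M)\le2$, and it is preserved by connected sums.

**Theorem 1.** *Suppose $M$ satisfies $(*)$. If $(M,g)$ is not conformal to $\mathbb S^3$, then*
$$Y(M,g)<Y(\mathbb S^3)\qquad\text{and}\qquad S(M,g)<S(\mathbb S^3).$$
*For every $g$, both infima are attained, and (1) and (2) have Hölder continuous ground states.*

In particular, every non-round conformal class on such an $M$ contains a smooth metric whose first positive curl eigenvalue satisfies $\lambda_1^+\mathrm{Vol}^{1/3}<2(2\pi^2)^{1/3}$. Indeed, $\lambda_1^+(\rho^2g)\le\int\rho^{-1}|d\alpha|^2/\int\alpha\wedge d\alpha$. Take a smooth near-minimizer $\alpha$ and $\rho=(|d\alpha|^2+\delta)^{1/4}$ with $\delta$ small.

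**Theorem 2.** *Let $\Omega\subset\mathbb R^3$ be a smooth bounded domain whose closure is diffeomorphic to a closed ball. Then*
$$\bar S(\Omega)\le\bar S(\mathbb B)<S(\mathbb S^3),$$
*with equality on the left only for round balls. Moreover $\bar S(\Omega)$ is attained, and (2) has a ground state in $W_0(\Omega)$.*

This covers all smooth bounded convex domains. By contrast, the scalar Sobolev constant is independent of the domain and is never attained on a bounded one.

Both theorems rest on the positive mass theorem of Section 3, and neither proof needs to know the optimizers on the sphere or ball. The paper does not settle the exponent $p=2$, domains of other topological type, or Theorem 1 without $(*)$.

The overall scheme is Schoen's [9]. The use of three functions of linear growth recalls the harmonic-function approach to the ADM mass [10]. Here positivity comes from the Jacobian being a null Lagrangian, as in quasiregular mapping theory and the Murat–Tartar translation method.

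## 2. Minimizing pairs

We identify 3-forms with functions using the volume form. Put $N(\eta)=|\eta|\star\eta$, so that $N^{-1}(\omega)=|\omega|^{-1/2}\star\omega$. The map $N$ is conformally invariant, as are $\int|\eta|^3$ for 1-forms and $\int|\omega|^{3/2}$ for 2-forms. We use two standard facts.

**(F1)** [11, 12] The exact $L^{3/2}$ 2-forms on $M$ form a closed space $\mathcal E(M)$, in which smooth exact forms are dense. They have primitives in $W^{1,3/2}\subset L^3$, given by a bounded linear operator. On a Euclidean ball, a closed 2-form $\omega$ has a primitive $\gamma$ with $\|\gamma\|_3\le C\|\omega\|_{3/2}$, where $C$ is independent of the radius.

**(F2)** [13] Let $h\in W^{1,3}$ be 3-harmonic for a smooth metric, that is, $dN(dh)=0$. On small coordinate balls, for some $s>0$,
$$\sup_{\mathbb B_{r/2}}|dh|+r^s[dh]_{C^s(\mathbb B_{r/2})}\le Cr^{-1}\|dh\|_{L^3(\mathbb B_r)}.$$
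Also $h$ is smooth where $dh\neq0$.

### A common formulation

Let $K$ be one of $Y(M,g)$, $S(M,g)$, $\bar S(\Omega)$, with $\Omega$ as in Theorem 2. A pair $(\omega_1,\omega_2)$ is *admissible* in the following cases:

- for $S$, when $\omega_1,\omega_2\in\mathcal E(M)$;
- for $Y$, when $\omega_1=\omega_2\in\mathcal E(M)$;
- for $\bar S$, when $\omega_1\in dW_0(\Omega)$ and $\omega_2\in L^{3/2}(\Omega)$ is closed.

In the last case, identify $\bar\Omega$ diffeomorphically with a hemisphere. Call a form even or odd according to its pullback under the equatorial reflection. The admissible $\omega_1$ and $\omega_2$ are then the restrictions of the odd and the even elements of $\mathcal E(\mathbb S^3)$, respectively.

Indeed, elements of $W_0$ extend oddly, and smooth odd 1-forms lie in $W_0$ by a cutoff argument. The even extension of a closed 2-form is closed, because the odd part of a test function lies in $W_0^{1,3}$. Thus (F1) also supplies primitives on $\Omega$, that of $\omega_1$ lying in $W_0$. Odd extension likewise shows that the closed elements of $W_0$ form the space $dW_0^{1,3}$.

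Set
$$E=\frac12\int\big(|\omega_1|^{3/2}+|\omega_2|^{3/2}\big),\qquad L=\int\alpha\wedge\omega_2,$$
where $\alpha$ is any $L^3$ primitive of $\omega_1$, taken in $W_0$ on domains. The form $L$ is bounded, bilinear and independent of the metric. On $M$ it is symmetric. We claim that
$$K=\inf\{E^{4/3}/L:\ (\omega_1,\omega_2)\text{ admissible},\ L>0\}. \tag{3}$$
For $Y$ this is the definition. In the other cases, the allowed corrections $w$ form the annihilator of the admissible $\omega_2$. Hence $\inf_w\|\alpha+w\|_3=\sup_{\omega_2}L/\|\omega_2\|_{3/2}$. Finally $\|\omega_1\|_{3/2}\|\omega_2\|_{3/2}\le E^{4/3}$, with equality exactly when the norms agree. This proves (3).

Given a minimizer with $E=1$, put $\alpha_1=KN^{-1}(\omega_2)$ and $\alpha_2=KN^{-1}(\omega_1)$. The first variation gives
$$d\alpha_1=N(\alpha_2),\qquad d\alpha_2=N(\alpha_1),\qquad\|\alpha_1\|_3=K. \tag{4}$$
On a domain, varying $\omega_2$ shows that $\alpha_1-K^2\alpha\in dW_0^{1,3}$, so $\alpha_1\in W_0$. Hence $\alpha_1$ solves (1) or (2). Conversely, any nonzero solution $\alpha$ gives an admissible pair $(d\alpha,N(\alpha))$ with $E=L=\|\alpha\|_3^3$, so $\|\alpha\|_3\ge K$. **Minimizers therefore give ground states.**

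**Lemma 2.1.** *On a closed manifold, $L^3$ solutions of the system in (4) are Hölder continuous.*

*Proof.* On a small coordinate ball put $m(r)=\int_{\mathbb B_r}(|\alpha_1|^3+|\alpha_2|^3)\le1$. By (F1), $\alpha_i=d\phi+\gamma$ with $\|\gamma\|_3\le Cm(r)^{2/3}$. Let $h$ be 3-harmonic with $h-\phi\in W_0^{1,3}(\mathbb B_r)$. Then $\|dh\|_3\le Cm(r)^{1/3}$. Both $N(\alpha_i)$ and $N(dh)$ are closed, so monotonicity of $N$ gives
$$c\|\alpha_i-dh\|_3^3\le\int(\alpha_i-dh)\wedge(N(\alpha_i)-N(dh))=\int\gamma\wedge(N(\alpha_i)-N(dh))\le Cm(r)^{4/3}.$$
By (F2), $m(\rho)\le C\big((\rho/r)^3+m(r)^{1/3}\big)m(r)$ for $\rho\le r/2$. Since $m(r)\to0$ uniformly in the centre, iteration gives $m(r)\le C_\delta r^{3-\delta}$ for every $\delta>0$. Using (F2) again,
$$\inf_{c\in\mathbb R^3}\int_{\mathbb B_\rho}|\alpha_i-c|^3\le C(\rho/r)^{3+3s}r^{3-\delta}+Cr^{4-4\delta/3}.$$
For $r=\rho^{7/8}$ and small $\delta$, this is $O(\rho^{3+s'})$ with $s'>0$. Campanato's criterion applies. ∎

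Define local constants $K_x$ as follows. On $M$, let $K_x$ be $Y(\mathbb S^3)$ or $S(\mathbb S^3)$, as appropriate. On $\bar\Omega$, let $K_x=S(\mathbb S^3)$ at interior points and $K_x=\bar S(\mathbb B)$ at boundary points. The next lemma is a version of Lions's principle [14].

**Lemma 2.2.** *Suppose $K\le K_x$ for all $x$. A minimizing sequence for (3) with $E=1$ has a subsequence that either converges strongly, or whose energy densities converge to a Dirac mass at a point $x$ with $K_x=K$.*

*Proof.* Assume $\omega_i^n\rightharpoonup\omega_i$, and let $\gamma_i^n$ be the primitive of $\omega_i^n-\omega_i$ from (F1). It is bounded in $L^3$ and tends to zero in $L^{3/2}$. Along a subsequence, as measures,
$$\tfrac12\sum_i|\omega_i^n|^{3/2}\rightharpoonup\mu,\qquad \tfrac12\sum_i|d\gamma_i^n|^{3/2}\rightharpoonup\tilde\mu,\qquad\gamma_1^n\wedge d\gamma_2^n\rightharpoonup\nu .$$
By the triangle inequality, $\mu$ and $\tilde\mu$ have the same atoms, of masses $t_x$. Put $t_*=E(\omega_1,\omega_2)$. Lower semicontinuity gives $t_*+\sum t_x\le1$. Bilinearity gives $1/K=L(\omega_1,\omega_2)+\int d\nu$.

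Apply (3) to $(d(\chi\gamma_1^n),d(\chi\gamma_2^n))$, with $\chi$ smooth and $0\le\chi\le1$. Terms containing $d\chi$ vanish in the limit, so
$$\int\chi^2d\nu\le K^{-1}\Big(\int\chi^{3/2}d\tilde\mu\Big)^{4/3}.$$
By approximation, $\nu(A)\le K^{-1}\tilde\mu(A)^{4/3}$ for Borel sets $A$. Partitioning into sets of small $\tilde\mu$-measure shows that $\nu\le0$ away from the atoms of $\tilde\mu$.

Now shrink the support of $\chi$ to $x$. A chart at $x$ is then almost isometric to a piece of Euclidean space or of a half-space. These are conformal to the punctured sphere and the ball, so $\nu(\{x\})\le K_x^{-1}t_x^{4/3}$. Therefore
$$1\le t_*^{4/3}+\sum_x (K/K_x)\,t_x^{4/3}.$$
Either $t_*=1$, which gives strong convergence, or $t_x=1$ and $K_x=K$ for some $x$. ∎

**Lemma 2.3.** *We have $\bar S(\mathbb B)<S(\mathbb S^3)$. The constants $Y(\mathbb S^3)$, $S(\mathbb S^3)$ and $\bar S(\mathbb B)$ are attained.*

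*Proof.* On $\mathbb S^3$, let $\|\omega_1\|_{3/2}=\|\omega_2\|_{3/2}=1$ and $\omega_\pm=\omega_1\pm\omega_2$. Clarkson's inequality gives $\|\omega_+\|_{3/2}^3+\|\omega_-\|_{3/2}^3\le8$. Using the value of $Y(\mathbb S^3)$ from [6] for both orientations,
$$4L(\omega_1,\omega_2)=L(\omega_+,\omega_+)-L(\omega_-,\omega_-)\le\frac{2^{1/3}8^{2/3}}{2(2\pi^2)^{1/3}}.$$
Thus $S(\mathbb S^3)\ge2\pi^{2/3}$.

On the hemisphere $\{x_2>0\}$, take $\alpha_1=x_1dx_2-x_2dx_1$ and $\alpha_2=x_3dx_4-x_4dx_3$. The first is odd. They satisfy $d\alpha_1=2\star\alpha_2$ and $d\alpha_2=2\star\alpha_1$, and each $|\alpha_i|^2$ is uniformly distributed on $[0,1]$. The pair $(d\alpha_1,d\alpha_2)$ thus has $E=2^{3/2}\cdot\frac47\pi^2$ and $L=\pi^2$. Hence
$$\bar S(\mathbb B)\le4(4/7)^{4/3}\pi^{2/3}<2\pi^{2/3}.$$

For attainment, use Hersch's normalization. Apply orientation-preserving Möbius maps of $\mathbb S^3$ or $\mathbb B$ to a minimizing sequence so that each energy density has centre of mass zero. This excludes a Dirac limit on the sphere. On the ball it allows one only at the centre, where $K_x>K$. Lemma 2.2 applies. ∎

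## 3. The positive mass theorem

For a vector $B\in\mathbb R^3$, write $\iota_B=B\lrcorner(dy_1\wedge dy_2\wedge dy_3)$ and
$$T(B)=|B|^{-1/2}B\otimes B-\tfrac13|B|^{3/2}I .$$
Let $\hat g=I+h$ be a metric uniformly equivalent to the Euclidean one. The density of $|\iota_B|^{3/2}_{\hat g}\,dv_{\hat g}$ with respect to $dy$ is
$$e(y,B)=\frac{\hat g(B,B)^{3/4}}{(\det\hat g)^{1/4}}=|B|^{3/2}+\tfrac34T(B):h+O(|h|^2|B|^{3/2}). \tag{5}$$
Note that $\sum_iT(a_i)=0$ for every orthonormal frame $(a_1,a_2,a_3)$.

Let $X=M\setminus\{p\}$, with positively oriented coordinates $y$ identifying a punctured neighbourhood of $p$ with the exterior of a ball. Let $\hat g$ be a measurable metric on $X$, locally bounded above and below, such that
$$\hat g=I+O(|y|^{-2}).$$
Put $X_R=X\setminus\{|y|>R\}$. Multiplying $y$ by a cutoff gives a smooth map $\Pi:X\to\mathbb R^3$ with $\Pi=y$ for $|y|\ge R_0$ and $\Pi(X_{R_0})\subset\bar{\mathbb B}_{R_0}$. Set $J=\Pi^*(dy_1\wedge dy_2\wedge dy_3)$. By Stokes, $\int_{X_R}J=|\mathbb B_R|$ for $R\ge R_0$.

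For a positive orthonormal frame $a=(a_1,a_2,a_3)$ and 1-forms $\beta_i\in C_c^\infty(X)$, define
$$\mathcal R(a,\beta)=\int_X\Big(\sum_{i=1}^3|\Pi^*\iota_{a_i}+d\beta_i|^{3/2}-3J\Big),\qquad \mathfrak m(a)=-\inf_\beta\mathcal R(a,\beta).$$
By (5) the integrand is $O(|y|^{-4})$, uniformly in $a$. The *mass* $\mathfrak m$ is the energy saved by carrying three orthogonal uniform flows through $X$ instead of $\mathbb R^3$.

**Theorem 3.** *If $M$ satisfies $(*)$, then $\mathfrak m(a)\ge0$ for every $a$. Suppose also that $\hat g$ is conformal to a smooth metric $g$ on $M$. If $\mathfrak m(a)=0$ for some $a$, then $(M,g)$ is conformal to $\mathbb S^3$.*

The proof rests on an exact formula. Put $\eta_i^0=d(a_i\cdot\Pi)$ and $\omega_i^0=\Pi^*\iota_{a_i}$. Then $\omega_1^0=\eta_2^0\wedge\eta_3^0$, cyclically, and $\eta_i^0\wedge\omega_i^0=J$. Let $\mathcal Z$ be the space of closed 1-forms in $L^2\cap L^3(X,\hat g)$. For $\theta\in\mathcal Z^3$, write $\eta_i=\eta_i^0+\theta_i$ and
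$$\mathcal D(\eta)=\tfrac13\sum_i|\eta_i|^3-\eta_1\wedge\eta_2\wedge\eta_3 .$$
By the Hadamard and AM–GM inequalities, $\mathcal D\ge0$. Equality at a point means that the $\eta_i$ all vanish, or form a positive orthogonal coframe with equal lengths.

**Proposition 3.1.** *For every $M$,*
$$\tfrac23\,\mathfrak m(a)=\min_{\theta\in\mathcal Z^3}\Big\{\int_X\mathcal D(\eta)+\int_X\theta_1\wedge\theta_2\wedge\theta_3\Big\}. \tag{6}$$
*The minimum is attained by forms with $dN(\eta_i)=0$. Under $(*)$, the last integral vanishes.*

*Proof.* **Step 1: smooth compactly supported closed forms are dense in $\mathcal Z$.** On the simply connected end, write $\theta\in\mathcal Z$ as $du$. Outside $X_R$, replace it by $d(\chi_R(u-u_R))$. Here $u_R$ is the mean of $u$ on $\{R<|y|<2R\}$, and $\chi_R$ falls from 1 to 0 on that annulus, with $|d\chi_R|\le C/R$. By Poincaré's inequality, the error in $L^q$ is at most $C\|\theta\|_{L^q(|y|>R)}$ for $q=2,3$.

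The new form is a closed $L^3$ form on $M$ vanishing near $p$. It equals $\gamma+dv$, with $\gamma$ smooth and closed, $v\in W^{1,3}$, and both zero near $p$. Smoothing $v$ proves the claim.

Since $\eta_i^0$ is bounded and exact, Stokes and density in $L^2$ give
$$\int_X\eta_i^0\wedge\theta_j\wedge\theta_k=0. \tag{7}$$
Under $(*)$, density in $L^3$ gives $\int\theta_1\wedge\theta_2\wedge\theta_3=0$.

**Step 2: an identity.** Let
$$G(\eta,\omega)=\tfrac13|\eta|^3+\tfrac23|\omega|^{3/2}-\eta\wedge\omega .$$
Then $G\ge0$, with equality exactly when $\omega=N(\eta)$. Put $w=(1+|\Pi|)^{-4}\in L^1(X)$. We have
$$\begin{gathered}c(|\theta|^2+|\theta|^3)-Cw\le G(\eta_i^0+\theta,\omega_i^0)\le C(|\theta|^2+|\theta|^3+w),\\
G(\eta_i^0,\omega_i^0+\sigma)\le C\big(\min\{|\sigma|^2,|\sigma|^{3/2}\}+w\big).\end{gathered} \tag{8}$$
On compact sets these bounds are immediate. Near infinity they follow from Taylor's formula, because $|\eta_i^0|\to1$ and $\omega_i^0=N(\eta_i^0)+O(|y|^{-2})$.

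For any 2-forms $\sigma_i$, expanding the wedge products gives
$$\begin{aligned}&\sum_i\Big(\tfrac23|\omega_i^0+\sigma_i|^{3/2}-\eta_i^0\wedge\sigma_i\Big)-2J\\
&\quad=\sum_iG(\eta_i,\omega_i^0+\sigma_i)-\mathcal D(\eta)+\sum_i\theta_i\wedge\sigma_i-\sum_{\rm cyc}\eta_i^0\wedge\theta_j\wedge\theta_k-\theta_1\wedge\theta_2\wedge\theta_3 .\end{aligned} \tag{9}$$
Taking $\sigma=0$ shows that $\mathcal D(\eta)\in L^1$ for every $\theta\in\mathcal Z^3$.

Let $\mathcal P(\sigma)$ be the integral of the left side of (9). Taking $\theta=0$ and using (8), we see that $\mathcal P$ is convex and bounded on bounded subsets of $(L^2+L^{3/2})^3$. It is therefore continuous. By Stokes, $\mathcal P(d\beta)=\frac23\mathcal R(a,\beta)$.

Let $\mathcal B$ be the closure of $dC_c^\infty(X)$ in $L^2+L^{3/2}$. Then $\inf_{\mathcal B^3}\mathcal P=-\frac23\mathfrak m(a)$. The dual of $L^2+L^{3/2}$ is $L^2\cap L^3$, so by Hahn–Banach $\mathcal B$ and $\mathcal Z$ are each other's annihilators. Integrating (9) and using (7), we obtain, for $\sigma\in\mathcal B^3$ and $\theta\in\mathcal Z^3$,
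$$\mathcal P(\sigma)=\sum_i\int G(\eta_i,\omega_i^0+\sigma_i)-\int\mathcal D(\eta)-\int\theta_1\wedge\theta_2\wedge\theta_3. \tag{10}$$
Since $G\ge0$, this proves "$\le$" in (6).

**Step 3: equality.** By (8), the strictly convex functional $\theta\mapsto\int G(\eta_i^0+\theta,\omega_i^0)$ is continuous and coercive on the reflexive space $\mathcal Z$. Let $\theta_i$ be its unique minimizer, and put $\sigma_i=N(\eta_i)-\omega_i^0$. Then
$$|\sigma_i|\le C(|\theta_i|+|\theta_i|^2+w^{1/2}),$$
so $\sigma_i\in L^2+L^{3/2}$. The Euler–Lagrange equation says that $\sigma_i$ annihilates $\mathcal Z$. Hence $\sigma_i\in\mathcal B$, and in particular $N(\eta_i)$ is closed. For this choice the $G$ terms in (10) vanish, which gives equality in (6). ∎

*Proof of Theorem 3.* Nonnegativity follows from (6). Suppose $\mathfrak m(a)=0$. The forms of Step 3 then satisfy $\mathcal D(\eta)=0$. By conformal invariance we may work with $g$.

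The local primitives of the $\eta_i$ are 3-harmonic. By (F2), the common length $\rho=|\eta_i|_g$ is continuous, and it is smooth on $U=\{\rho>0\}$. Moreover $\int\rho^3dv_g=\infty$, because $\eta_i^0\notin L^3$ and $\theta_i\in L^3$. In particular $U\ne\emptyset$.

On $U$, the metric $g_0=\sum\eta_i^2=v^{-2}g$, where $v=1/\rho$, is flat. Let $P$ be the Schouten tensor of $g$, and put $q=|\nabla v|^2/(2v)$. The vanishing of the Schouten tensor of $g_0$ is the first equation below. The second follows by differentiating $q$:
$$\nabla^2v=qg-vP,\qquad dq=-P(\nabla v,\cdot).$$
This is the familiar prolongation of the conformally Einstein equation. Along any unit-speed curve it is a linear ODE for $(v,\nabla v,q)$ with bounded coefficients. So $v$ cannot blow up along a curve of finite length, and $U=X$.

Since $X$ has finite $g$-diameter, $v$ and $\nabla v$ are bounded. Thus $v$ has a Lipschitz extension to $p$, and $\int v^{-3}=\infty$ forces $v(p)=0$. Hence $v\le C\operatorname{dist}(\cdot,p)$, and $g_0$ is complete.

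A complete flat 3-manifold with a parallel coframe is $\mathbb R^3/\Gamma$ for a discrete group $\Gamma$ of translations. If $\Gamma\ne0$, a noncontractible loop of fixed $g_0$-length passes through every point. For a point close to $p$, that loop lies in a punctured ball, which is simply connected. Hence $\Gamma=0$, and $M$ is simply connected.

The Cotton tensor of $g$ vanishes on $X$, and so on $M$. Thus $M$ is closed, simply connected and locally conformally flat. By Kuiper's theorem [15] it is conformal to $\mathbb S^3$. ∎

**Proposition 3.2.** *Theorem 3 fails without $(*)$. If a flat torus contains an embedded closed round ball of more than half its volume, then $\mathfrak m(a)<0$ for every $a$, in the inverted flat chart. This includes the cubic torus, since $\pi/6>1/2$.*

*Proof.* Normalize the ball to be $\{|x|\le1\}$, let $V$ be the volume of the torus, and take $y=-x/|x|^2$. Put $\eta_i=a_i\cdot dy$ in the ball and $\eta_i=-a_i\cdot dx$ outside. Since $y=-x$ on $|x|=1$, these forms are closed.

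Then $\mathcal D=0$ in the ball and $\int\mathcal D=2(V-|\mathbb B|)$. The form $\theta_i=\eta_i-\eta_i^0$ vanishes near $p$ and is cohomologous to $-a_i\cdot dx$. So the last integral in (6) equals $-V$, and $\frac23\mathfrak m(a)\le V-2|\mathbb B|<0$. ∎

## 4. Proof of Theorem 1

Assume $(*)$, and assume $(M,g)$ is not conformal to $\mathbb S^3$. By Section 2, it suffices to prove the strict inequalities.

**Step 1: the chart.** Fix $p\in M$. After a conformal change, normal coordinates $x$ at $p$ satisfy $\det g=1+O(|x|^4)$ [16, Theorem 5.1]. Orient them so that $y=x/|x|^2$ is positive. Let $\hat g$ be a metric on $X$ conformal to $g$ and equal to $|y|^4g$ near $p$. In the coordinates $y$ we have $\hat g=I+h$, with
$$h=O(|y|^{-2}),\qquad h(y)y=0,\qquad\operatorname{tr}h=O(|y|^{-4}).$$
The middle identity is the Gauss lemma.

Let $\langle\cdot\rangle$ denote the average over $Q\in SO(3)$. The symmetric matrix $\langle Qh(Q^{-1}y)Q^{-1}\rangle$ annihilates $y$ and commutes with rotations about $y$. It is therefore a multiple of the projection onto $y^\perp$. Taking traces gives
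$$\langle Qh(Q^{-1}y)Q^{-1}\rangle=O(|y|^{-4}). \tag{11}$$

**Step 2: the averaged gain.** By Theorem 3, every frame $a$ admits some $\beta$ with $\mathcal R(a,\beta)<0$. For fixed $\beta$, $\mathcal R$ is continuous in $a$. By compactness there are $\mu>0$ and a finite set $\mathcal F\subset C_c^\infty(X)$ such that every frame admits $\beta\in\mathcal F^3$ with $\mathcal R(a,\beta)\le-4\mu$.

For a unit vector $b$, let $\beta_b$ be the first element of $\mathcal F$, in a fixed ordering, that minimizes $\int_{X_R}|\Pi^*\iota_b+d\beta|^{3/2}$. This choice is measurable in $b$ and independent of $R$ for large $R$. Extend it by $\beta_{tb}=t\beta_b$ for $t\ge0$. The part of $\mathcal R$ outside $X_R$ is $O(1/R)$. Averaging over frames therefore gives, for all $b\in\mathbb R^3$ and all large $R$,
$$\Big\langle\int_{X_R}|\Pi^*\iota_{Q^{-1}b}+d\beta_{Q^{-1}b}|^{3/2}\Big\rangle\le(|\mathbb B_R|-\mu)|b|^{3/2}. \tag{12}$$

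**Step 3: transplanting an optimizer.** Let $K_0$ be $Y(\mathbb S^3)$ or $S(\mathbb S^3)$, and take a minimizing pair with $E=1$ and $L=1/K_0$. In stereographic coordinates it is $(\iota_{B_1},\iota_{B_2})$. The fields $B_i$ are bounded and continuous by Lemma 2.1. After a translation, $b_i=B_i(0)$ satisfies $b_1\ne0$. Put $B_i^\varepsilon(y)=\varepsilon^2B_i(\varepsilon y)$, which preserves $E$ and $L$.

Fix a large $R$, and let $\varepsilon\to0$. By (F1), there is $\gamma_i$ on $\mathbb B_{3R}$ with
$$d\gamma_i=\iota_{B_i^\varepsilon}-\varepsilon^2\iota_{b_i},\qquad\|\gamma_i\|_3+\|d\gamma_i\|_{3/2}=o(\varepsilon^2).$$
Let $A_i\in L^3(\mathbb R^3)$ be a primitive of $\iota_{B_i^\varepsilon}$. After subtracting the differential of a compactly supported $W^{1,3}$ function, we may assume
$$A_i=\tfrac12\varepsilon^2(b_i\times y)\cdot dy+\gamma_i\quad\text{on }\mathbb B_{2R}.$$
Take $\chi\in C_c^\infty(\mathbb B_{2R})$ equal to 1 near $\bar{\mathbb B}_R$, and define
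$$\alpha_i^Q=\Pi^*Q^*(A_i-\chi\gamma_i)+\varepsilon^2\beta_{Q^{-1}b_i}.$$
The pullback makes sense because $A_i-\chi\gamma_i$ is smooth near $\bar{\mathbb B}_R$ and $\Pi$ is a diffeomorphism on $\{|y|>R_0\}$.

By conformal invariance, $\alpha_i^Q\in L^3(M)$ and $d\alpha_i^Q\in L^{3/2}(X)$. A cutoff argument shows that the point $p$ does not contribute to $d\alpha_i^Q$. If $B_1=B_2$, we make identical choices for $i=1,2$. Thus $(d\alpha_1^Q,d\alpha_2^Q)$ is admissible on $M$.

**Step 4: estimates.** Outside $X_{2R}$, the integrand of $L$ is $Q^*(A_1\wedge dA_2)$. On $X_{2R}$, and on $\mathbb B_{2R}$, the potentials are $O(\varepsilon^2)$ in $L^3$ and their differentials are $O(\varepsilon^2)$ in $L^{3/2}$. Hence, uniformly in $Q$,
$$L=1/K_0+O(\varepsilon^4).$$

On $X_{2R}$, the form $\varepsilon^{-2}d\alpha_i^Q$ converges in $L^{3/2}$, uniformly in $Q$, to the form in (12) with $b=b_i$. Therefore
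$$\Big\langle\int_{X_{2R}}|d\alpha_i^Q|^{3/2}\Big\rangle\le\int_{\mathbb B_{2R}}|B_i^\varepsilon|^{3/2}dy-\mu|b_i|^{3/2}\varepsilon^3+o(\varepsilon^3).$$
Outside $X_{2R}$, (5) and (11) give
$$\begin{aligned}\Big\langle\int_{X\setminus X_{2R}}|d\alpha_i^Q|^{3/2}\Big\rangle&\le\int_{|y|>2R}|B_i^\varepsilon|^{3/2}(1+C|y|^{-4})\,dy\\&\le\int_{|y|>2R}|B_i^\varepsilon|^{3/2}dy+\frac{C'\varepsilon^3}{R},\end{aligned}$$
with $C'$ independent of $R$ and $\varepsilon$.

Choose $R$ with $2C'/R<\mu|b_1|^{3/2}$. Then $\langle E\rangle\le1-c\varepsilon^3$ for some $c>0$ and all small $\varepsilon$. For some $Q$ it follows that
$$\frac{E^{4/3}}L\le\frac{(1-c\varepsilon^3)^{4/3}}{1/K_0+O(\varepsilon^4)}<K_0 .$$
This proves Theorem 1. ∎

## 5. Proof of Theorem 2

By Lemmas 2.2 and 2.3, it suffices to prove $\bar S(\Omega)<\bar S(\mathbb B)$ when $\Omega$ is not a round ball.

### The half-space optimizer

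Take a minimizing pair on the hemisphere with $E=1$. Extend $\omega_1$ oddly and $\omega_2$ evenly to $\mathbb S^3$. The first variation vanishes in directions of the same parity by minimality, and in directions of the opposite parity by symmetry. So Lemma 2.1 applies to the extended pair.

Project stereographically to $H=\{y_3>0\}$. We obtain fields $B_1,B_2$ that are continuous on $\bar H$ and are $O(|y|^{-4})$ at infinity. By parity, $B_1$ is tangent and $B_2$ is normal on $\partial H$. Put $T=T(B_1)+T(B_2)$. On $\partial H$,
$$Te_3=\tau e_3,\qquad\tau=\tfrac23|B_2|^{3/2}-\tfrac13|B_1|^{3/2}.$$
Compactly supported diffeomorphisms of $H$ preserve $L$. By minimality and (5), $\operatorname{div}T=0$ in $H$. Consequently
$$\int_HT:\nabla\zeta=-\int_{\partial H}\tau\zeta_3 \tag{13}$$
for $\zeta\in C_c^\infty(\bar H)$. By cutting off, (13) extends to bounded $\zeta$ that are smooth away from $0$ and satisfy $|\nabla\zeta|\le C/|y|$.

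We may translate the pair horizontally and rotate it about the vertical axis. We write $B_i^\varepsilon=\varepsilon^2B_i(\varepsilon\,\cdot)$ and $T^\varepsilon=\varepsilon^3T(\varepsilon\,\cdot)$.

### The chart

Fix $p\in\partial\Omega$, and send its mean curvature sphere to a plane by a Möbius map. We may then assume that $p=0$ and that, near $0$,
$$\Omega=\{x_3>f(x_1,x_2)\},\qquad f=c(x_1^2-x_2^2)+O(|x|^3).$$
Here $c=0$ exactly when $p$ is umbilic.

By the disc theorem, applied to half-discs at the boundary, there is a diffeomorphism $F:\bar H\cup\{\infty\}\to\bar\Omega$ equal to $x+fe_3$ near $0$. Conjugating $F$ by the inversion $x\mapsto x/|x|^2$ gives a diffeomorphism $\Psi=\mathrm{id}+\xi$ from $\bar H$ onto the closure of a Möbius image $\Omega'$ of $\Omega$. For large $|y|$,
$$\Psi(y)=|y|^2\frac{y+se_3}{|y+se_3|^2},\qquad s=|y|^2f\Big(\frac{(y_1,y_2)}{|y|^2}\Big).$$
Hence $\xi$ is bounded, and
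$$\nabla\xi=c\nabla\xi_0+O(|y|^{-2}),\qquad\xi_0=\frac{y_1^2-y_2^2}{|y|^2}\Big(e_3-\frac{2y_3y}{|y|^2}\Big). \tag{14}$$
So $\bar S(\Omega)$ is given by (3) on $H$, with $E$ computed in the metric $\hat g$ obtained by pulling back the Euclidean metric under $\Psi$. For this metric, (5) reads
$$e(y,B)=|B|^{3/2}+\tfrac32T(B):\nabla\xi+O(|\nabla\xi|^2|B|^{3/2}). \tag{15}$$

### Case A: $\tau\not\equiv0$

Since $\partial\Omega$ is not a round sphere, we can choose $p$ non-umbilic, so $c\neq0$. Identify $\partial H$ with $\mathbb C$, and let $k=\tau*(z/\bar z)$. Since $\partial_z^2(z/\bar z)=\pi\delta_0$, the continuous function $k$ is not identically zero.

After a translation, $k(0)\ne0$. Rotating the pair by an angle $\vartheta$ multiplies $k(0)$ by $e^{2i\vartheta}$, so we may assume $c\operatorname{Re}k(0)>0$. By (13) and scaling,
$$\int_HT^\varepsilon:\nabla\xi_0=-\varepsilon\operatorname{Re}k(0).$$
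The errors in (14) and (15) contribute at most $C\sum_i\int|B_i^\varepsilon|^{3/2}|y|^{-2}dy=O(\varepsilon^2)$. In the metric $\hat g$, the pair $(B_1^\varepsilon,B_2^\varepsilon)$ therefore has
$$E=1-\tfrac34c\,\varepsilon\operatorname{Re}k(0)+O(\varepsilon^2)<1$$
for small $\varepsilon$, while $L$ is unchanged. Hence $\bar S(\Omega)<\bar S(\mathbb B)$.

### Case B: $\tau\equiv0$

First, $B_2$ does not vanish identically on $\partial H$. Otherwise both fields would extend by zero to an admissible pair on $\mathbb S^3$ with the same $E$ and $L$, contradicting $\bar S(\mathbb B)<S(\mathbb S^3)$. After a translation, and using $\tau=0$,
$$|B_2(0)|^{3/2}=\kappa>0,\qquad|B_1(0)|^{3/2}=2\kappa. \tag{16}$$

Choose $p$ umbilic. Such a point exists because a topological 2-sphere carries no line field. Then $|\nabla\xi|\le C(1+|y|)^{-2}$. Reflect $\hat g$ evenly to $X=\mathbb R^3$. Apply Proposition 3.1 with $M$ the sphere, $\Pi=\mathrm{id}$ and $a=(e_1,e_2,e_3)$.

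We claim that $\mathfrak m(a)>0$. Otherwise the forms $\eta_i=d\phi_i$ from Step 3 of that proof satisfy $\mathcal D(\eta)=0$. By uniqueness of the minimizer, $\eta_3$ is odd. So we may take $\phi_3=0$ on $\partial H$.

As in the proof of Theorem 3, $(\phi_1,\phi_2,\phi_3)\circ\Psi^{-1}$ is a smooth conformal immersion of $\Omega'$. By Liouville's theorem it is a Möbius map. It sends $\partial\Omega'$ into a plane, so $\partial\Omega$ is a round sphere. This contradiction proves the claim.

Choose $\beta_1,\beta_2,\beta_3$ with $\mathcal R(a,\beta)<0$. By convexity and symmetry, we may take $\beta_1,\beta_2$ odd and $\beta_3$ even. Put
$$I_j=\int_H\Big(e(y,e_j+\operatorname{curl}\beta_j)-1-\tfrac32T(e_j):\nabla\xi\Big)dy,$$
where curl is the Euclidean one. These integrals converge by (15). Since $\sum_jT(e_j)=0$,
$$I_1+I_2+I_3=\tfrac12\mathcal R(a,\beta)<0.$$
Hence $2I_j+I_3<0$ for some $j\in\{1,2\}$.

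Rotate the optimizer so that $B_1(0)=s_1e_j$ and $B_2(0)=s_2e_3$ for real $s_1,s_2$. Consider the admissible pair
$$B_1^\varepsilon+\varepsilon^2s_1\operatorname{curl}\beta_j,\qquad B_2^\varepsilon+\varepsilon^2s_2\operatorname{curl}\beta_3 .$$
The $\beta$'s have compact support and $B_i^\varepsilon=O(\varepsilon^2)$. By the symmetry of $L$ on the double, this pair has $L=1/\bar S(\mathbb B)+O(\varepsilon^4)$.

By (13), $\int_HT^\varepsilon:\nabla\xi=0$. So $E-1$ is the integral of the new energy density minus $\frac12\sum_i|B_i^\varepsilon|^{3/2}+\frac34T^\varepsilon:\nabla\xi$. By (15), this integrand is bounded by $C\varepsilon^3(1+|y|)^{-4}$. Dominated convergence and (16) give
$$E=1+\tfrac12\kappa(2I_j+I_3)\varepsilon^3+o(\varepsilon^3).$$
Thus $E^{4/3}/L<\bar S(\mathbb B)$ for small $\varepsilon$. This proves Theorem 2. ∎
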